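\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\roman{enumi})}

\subjclass[2020]{Primary 46B03, 46B20; Secondary 46B07, 46B26}
\keywords{Renorming, dual norm, ALUR norm, MLUR norm, Kadec property, spaces not containing $\ell_1$, cotype}
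\title[Dual ALUR norms and spaces not containing $\ell_1$]{Dual average locally uniformly rotund norms characterize the separable spaces not containing $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a separable Banach space contains no copy of $\ell_1$ if and only if it can be renormed so that every point of the dual unit sphere is a denting point of the dual ball. It is also equivalent to ask for a dual norm with the Kadec--Klee property, or for a midpoint locally uniformly rotund dual norm. In addition, we construct a separable space whose dual has cotype $q$ for every $q>2$, but has no equivalent norm, dual or not, with any of these properties.
\end{abstract}

\maketitle

\section{Introduction}
One of the aims of renorming theory is to recognize isomorphic properties of a Banach space from the best shape that can be given to its ball, or to its dual ball; see the monographs \cite{DGZ,GMZ}. The model result goes back to Kadec, Klee and Asplund: a separable space has separable dual if and only if it has an equivalent norm whose dual is \emph{locally uniformly rotund} (LUR). On the other hand, a \emph{rotund} (R) dual norm can be found for every separable space. Between these two notions lie the \emph{almost}, the \emph{average} (ALUR) and the \emph{midpoint} (MLUR) local uniform rotundity:
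\[
\text{LUR}\ \Rightarrow\ \text{almost LUR}\ \Rightarrow\ \text{ALUR}\ \Rightarrow\ \text{MLUR}\ \Rightarrow\ \text{R}.
\]
Here ALUR means that all points of the sphere are denting points or, equivalently, that the norm is rotund and has the Kadec property.

De Bernardi and Somaglia \cite{DS} showed that every infinite-dimensional separable Banach space carries a G\^ateaux smooth ALUR norm which is not LUR; further separations of this kind appear in \cite{DPS,HQ}. These results concern individual norms. Up to renorming there is no difference between ALUR and LUR, by a theorem of Troyanski \cite{Tro}. Dual norms behave differently. Schachermayer \cite{Sch} proved that the canonical norm of the dual of the James tree space $JT$ has the Kadec--Klee property, although $JT$ is separable and $JT^*$ is not (see also Girardi \cite{Gir}). So the intermediate notions may single out a class of spaces of their own.

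\begin{problem}\label{p:dual}
Which separable Banach spaces have an equivalent norm whose dual norm is ALUR? Or MLUR? Or has the Kadec--Klee property?
\end{problem}

A second question appears if the new norm of $X^*$ is not required to be a dual one. The classical obstruction is then $\ell_\infty$, which has no equivalent LUR norm \cite[Section~II.7]{DGZ}. For duals of Banach lattices it is the only one \cite{DGL}. For general Banach spaces it is not, as Haydon and Zizler showed \cite{HZ}, but we know of no such example among the duals of separable spaces.

\begin{problem}\label{p:nondual}
Let $X$ be separable and suppose that $X^*$ does not contain $\ell_\infty$. Does $X^*$ have an equivalent LUR norm, or at least an MLUR or a Kadec--Klee one?
\end{problem}

We solve both problems. The three questions in Problem~\ref{p:dual} have the same answer (see Theorem~\ref{t:main} below).

\begin{mainth}\label{t:A}
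For a separable Banach space $X$ the following are equivalent:
\begin{enumerate}
\item $X$ contains no isomorphic copy of $\ell_1$;
\item $X$ has an equivalent norm whose dual norm is ALUR;
\item $X$ has an equivalent norm whose dual norm has the Kadec--Klee property;
\item $X$ has an equivalent norm whose dual norm is MLUR.
\end{enumerate}
\end{mainth}

This is the counterpart, for Rosenthal's class of spaces not containing $\ell_1$, of the Kadec--Klee--Asplund theorem. It complements Godefroy's characterization \cite{God} of the spaces that \emph{do} contain $\ell_1$ by means of octahedral norms. In (ii) one cannot replace ALUR by almost LUR (Corollary~\ref{c:almost}).

Together with Troyanski's theorem, (ii) also yields an LUR norm on $X^*$, whose existence is asked for in \cite{HMO,Avi}. The substance of Theorem~\ref{t:A}, however, is that its norms are dual ones, and this cannot be deduced from LUR renormability. Indeed, an LUR norm on a nonseparable $X^*$ is never a dual norm, and $C[0,1]^*$ is LUR renormable although $C[0,1]$ fails (i)--(iv).

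Problem~\ref{p:nondual} has a negative answer, even if $X^*$ is assumed not to contain the spaces $\ell_\infty^n$ uniformly (see Theorem~\ref{t:example}).

\begin{mainth}\label{t:B}
There is a separable Banach space $X$ such that $X^*$ has cotype $q$ for every $q>2$, and no equivalent norm on $X^*$, dual or not, is MLUR or has the Kadec--Klee property. In particular, $X^*$ is not LUR renormable.
\end{mainth}

The paper is organized as follows. Section~\ref{s:prelim} fixes the terminology and collects the known results that we use. Section~\ref{s:main} contains the proof of Theorem~\ref{t:A}. Its main ingredient is a derivation of the dual ball indexed by finite sequences of vectors of $X$: the derived sets are weak$^*$ compact and convex, and an infinite branch of nonempty derived sets produces a copy of $\ell_1$. Section~\ref{s:example} is devoted to Theorem~\ref{t:B}. In Section~\ref{s:nonsep} we discuss the nonseparable setting, where the same construction gives a dual space of finite cotype with no rotund renorming.

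\section{Notation and preliminaries}\label{s:prelim}
All Banach spaces are real. We write $B_E$ and $S_E$ for the closed unit ball and the unit sphere of a Banach space $E$. A \emph{slice} of $B_E$ is its intersection with an open half-space. A \emph{dual norm} on $X^*$ is the dual of an equivalent norm on $X$; these are exactly the equivalent norms on $X^*$ whose unit ball is weak$^*$ closed. The \emph{weak} topology of $X^*$ is always $\sigma(X^*,X^{**})$. For a compact space $H$, we denote by $M(H)=C(H)^*$ the space of Radon measures on $H$.

\begin{definition}
The norm of a Banach space $E$ is said to be:
\begin{itemize}
\item \emph{rotund} if $S_E$ contains no nontrivial segment;
\item \emph{LUR} if $x_n\to x$ whenever $x,x_n\in S_E$ and $\|x+x_n\|\to2$;
\item \emph{almost LUR} if $x_n\to x$ whenever $x\in S_E$, $x_n\in B_E$, and $f(x_n)\to f(x)=1$ for some $f\in S_{E^*}$;
\item \emph{ALUR} if every $x\in S_E$ is a denting point of $B_E$, that is, it lies in slices of $B_E$ of arbitrarily small diameter;
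\item \emph{MLUR} if $y_n\to0$ whenever $x\in S_E$ and $\|x\pm y_n\|\to1$.
\end{itemize}
It has the \emph{Kadec property} if the weak and norm topologies agree on $S_E$, and the \emph{Kadec--Klee property} if they have the same convergent sequences in $S_E$.
\end{definition}

The space $E$ has \emph{cotype} $q$ if, for some constant $C$ and all $y_1,\dots,y_N\in E$,
\[
\Bigl(\sum_n\|y_n\|^q\Bigr)^{1/q}\leq C\Bigl(\E\Bigl\|\sum_n\theta_ny_n\Bigr\|^2\Bigr)^{1/2},
\]
where $\theta_1,\theta_2,\dots$ are independent symmetric random signs. A space of finite cotype contains neither $c_0$ nor $\ell_\infty$.

We gather in one statement the classical results needed below.

\begin{theorem}\label{t:known}
Let $X$ be a Banach space.
\begin{enumerate}
\item \textup{\cite{Tro,LLT}} The norm of $X$ is ALUR if and only if it is rotund and has the Kadec property.
\item \textup{\cite{Ros}} If $X$ does not contain $\ell_1$, then every bounded sequence in $X$ has a weakly Cauchy subsequence.
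\item \textup{\cite[Section~II.3]{DGZ}} If $X$ is separable, then $X^*$ is separable if and only if $X$ has an equivalent Fr\'echet smooth norm, if and only if $X^*$ has a dual LUR norm.
\end{enumerate}
\end{theorem}

To exclude the MLUR and Kadec--Klee properties simultaneously, we use the following notion. A norm is \emph{weakly flat} at $x\neq0$ if there is a weakly null sequence $(y_n)$ such that $\inf_n\|y_n\|>0$ and $\|x\pm y_n\|\to\|x\|$.

\begin{lemma}\label{l:flat}
An ALUR norm is MLUR and has the Kadec--Klee property. A norm which is weakly flat at some point has neither of these two properties.
\end{lemma}

\begin{proof}
An ALUR norm is Kadec--Klee by Theorem~\ref{t:known}(i). Let $x\in S_E$ and $\|x\pm y_n\|\to1$. Take a slice $\{y\in B_E: f(y)>a\}$ of diameter less than $\epsilon$ containing $x$, and signs $\theta_n$ with $\theta_nf(y_n)\geq0$. The normalization of $x+\theta_ny_n$ eventually belongs to this slice, so $\limsup_n\|y_n\|\leq\epsilon$. Hence the norm is MLUR.

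If the norm is weakly flat at $x$, we may assume $\|x\|=1$, and MLUR fails by definition. Moreover, $(x+y_n)/\|x+y_n\|$ tends to $x$ weakly but not in norm.
\end{proof}

\section{Main results}\label{s:main}
In this section we prove Theorem~\ref{t:A}. Building a norm from countably many sets, in which each point has small relative neighbourhoods, is a technique of Molt\'o, Orihuela and Troyanski \cite{MOT} and Raja \cite{Raj}. The use of derived sets for this purpose goes back to Lancien \cite{Lan}. Our task is to produce such sets, convex and weak$^*$ compact, from the sole assumption that $X$ does not contain $\ell_1$.

Let $X$ be a separable Banach space and let $D=\{d_n:n\in\N\}$ be a dense subset of $B_X$. Fix $\epsilon>0$ and put $\delta_j=2^{-j}\epsilon/8$ for $j\in\N$. A \emph{pattern} is a nonempty finite sequence $\tau=(x_1,\dots,x_m)$ of elements of $D$. For $A\subset X^*$, let $A[\tau,j]$ be the set of all $u\in A$ for which there exist $v_1,\dots,v_m\in A$ such that
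\begin{equation}\label{e:split}
\Bigl\|u-\frac1m\sum_{i=1}^mv_i\Bigr\|\leq\delta_j,\qquad (v_i-u)(x_i)\geq\epsilon\quad(i=1,\dots,m).
\end{equation}
Suppose that $A$ is convex and weak$^*$ compact. Then \eqref{e:split} defines a convex and weak$^*$ compact subset of $A^{m+1}$, and $A[\tau,j]$ is its projection on the first factor. Therefore the sets
\[
A_\emptyset=B_{X^*},\qquad A_{\tau_1\dots\tau_k}=A_{\tau_1\dots\tau_{k-1}}[\tau_k,k],
\]
indexed by the finite sequences of patterns, form a countable family of convex weak$^*$ compact sets.

\begin{lemma}\label{l:stop}
Let $u\in A_{\tau_1\dots\tau_k}$, where $k\geq0$, and suppose that $u\notin A_{\tau_1\dots\tau_k\tau}$ for every pattern $\tau$. Then $u$ has a weak neighbourhood $V$ such that $V\cap A_{\tau_1\dots\tau_k}\subset u+\epsilon B_{X^*}$.
\end{lemma}

\begin{proof}
Let $G=\{v\in A_{\tau_1\dots\tau_k}:\|v-u\|>\epsilon\}$, and suppose that $u$ belongs to the norm closed convex hull of $G$. Then there are $v_1,\dots,v_m\in G$, possibly with repetitions, whose average is within $\delta_{k+1}$ of $u$. Choosing $x_i\in D$ with $(v_i-u)(x_i)\geq\epsilon$, we get a pattern $\tau$ with $u\in A_{\tau_1\dots\tau_k\tau}$, a contradiction. So we can take for $V$ the complement of the norm closed convex hull of $G$.
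\end{proof}

We have to show that every point of $B_{X^*}$ falls under Lemma~\ref{l:stop} when $X$ does not contain $\ell_1$. The next lemma is where $\ell_1$ appears. It is close in spirit to the description of strongly regular operators by sets of small oscillation in \cite{GGMS}, and to the uniform convergence results of \cite{vH}; we give a direct proof.

Given positive integers $m_1,m_2,\dots$, let $\Omega=\prod_j\{1,\dots,m_j\}$ and let $\PP$ be the product of the uniform probabilities. For $\omega\in\Omega$ and $i\leq m_j$, we denote by $\omega^{j,i}$ the point obtained by replacing the $j$-th coordinate of $\omega$ by $i$.

\begin{lemma}\label{l:ell1}
Let $\phi\colon\Omega\to(B_{X^*},w^*)$ be a Borel map. Suppose that there are $\alpha>0$ and $x_{j,i}\in B_X$ such that
\begin{equation}\label{e:gain}
\int_\Omega\bigl(\phi(\omega^{j,i})-\phi(\omega)\bigr)(x_{j,i})\,d\PP(\omega)\geq\alpha\qquad(j\in\N,\ i\leq m_j).
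\end{equation}
Then $X$ contains $\ell_1$.
\end{lemma}

\begin{proof}
Denote the integrand in \eqref{e:gain} by $g_{j,i}$. These functions belong to the weakly compact set $\{g\in L_2(\PP):|g|\leq2,\ \int g\geq\alpha\}$. This set contains a function $g$ such that
\begin{equation}\label{e:often}
\limsup_{j}\frac{\#\{i\leq m_j:g_{j,i}\in V\}}{m_j}>0
\end{equation}
for every weak neighbourhood $V$ of $g$. Otherwise it would be covered by finitely many sets $V$ for which these proportions tend to $0$, which is absurd. Fix a Borel representative of $g$. The set $B=\{g>\alpha/2\}$ has positive measure.

\smallskip\noindent\textbf{Claim.} \emph{If $B_1,\dots,B_n\subset B$ are Borel sets of positive measure, then there is $x\in B_X$ whose oscillation on each of the sets $\phi(B_l)$ is greater than $\alpha/2$.}
\smallskip

Choose $\eta>0$ so small that
\[
V=\Bigl\{h\in L_2(\PP):\int_{B_l}(h-\alpha/2)\,d\PP>\eta\ \text{ for }l=1,\dots,n\Bigr\}
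\]
contains $g$. Put $B_l^{j,i}=\{\omega\in B_l:\omega^{j,i}\in B_l\}$ and $\beta_{j,i}=\sum_l\PP(B_l\setminus B_l^{j,i})$. Let $Z\subset\Omega$ depend only on the coordinates smaller than $j$. If $\omega\in B_l\setminus B_l^{j,i}$, then either $\omega\in B_l\setminus Z$ or $\omega^{j,i}\in Z\setminus B_l$. When $i$ is chosen uniformly and independently of $\omega$, the point $\omega^{j,i}$ has law $\PP$. Hence
\[
\frac1{m_j}\sum_{i}\PP(B_l\setminus B_l^{j,i})\leq\PP(B_l\triangle Z).
\]
Each $B_l$ can be approximated in measure by sets depending on finitely many coordinates, so $m_j^{-1}\sum_i\beta_{j,i}\to0$ as $j\to\infty$. By Markov's inequality, the proportion of indices $i$ with $\beta_{j,i}>\eta/2$ tends to $0$. By \eqref{e:often}, we can find $j$ and $i$ such that $g_{j,i}\in V$ and $\beta_{j,i}\leq\eta/2$. Since $g_{j,i}\leq2$, for every $l$ we have
\[
\int_{B_l^{j,i}}(g_{j,i}-\alpha/2)\,d\PP>\eta-2\beta_{j,i}\geq0.
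\]
Thus there is $\omega\in B_l$ with $\omega^{j,i}\in B_l$ and $g_{j,i}(\omega)>\alpha/2$. This proves the claim, with $x=x_{j,i}$.

\smallskip
Let $K\subset B_{X^*}$ be the support of the image under $\phi$ of the measure $\PP|_B$. It is nonempty, compact and metrizable in the weak$^*$ topology. Let $(V_l)_{l\in\N}$ be a base of $K$ consisting of nonempty sets. Each set $B\cap\phi^{-1}(V_l)$ has positive measure. By the claim, there are $z_n\in B_X$ such that the oscillation of $z_n$ on $V_l$ exceeds $\alpha/2$ whenever $l\leq n$.

Suppose that $X$ does not contain $\ell_1$. By Theorem~\ref{t:known}(ii), some subsequence $(z_{n_r})$ converges pointwise on $K$. The closed sets
\[
K_p=\{u\in K:|u(z_{n_r}-z_{n_p})|\leq\alpha/8\text{ for all }r\geq p\}\qquad(p\in\N)
\]
cover $K$, so one of them, say $K_p$, has nonempty interior in $K$. Choose $V_l\subset K_p$ on which the oscillation of $z_{n_p}$ is at most $\alpha/4$. For all $r\geq p$, the oscillation of $z_{n_r}$ on $V_l$ is then at most $\alpha/2$. This is impossible when $n_r\geq l$.
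\end{proof}

\begin{proposition}\label{p:wf}
Suppose that $X$ does not contain $\ell_1$. For every infinite sequence $(\tau_j)$ of patterns there is $k$ such that $A_{\tau_1\dots\tau_k}=\emptyset$.
\end{proposition}

\begin{proof}
Assume that all these sets are nonempty. Write $\tau_j=(x_{j,1},\dots,x_{j,m_j})$ and let $(\Omega,\PP)$ be as above. Denote by $\E_j$ the operation of averaging over the first $j$ coordinates, $\E_0$ being the identity.

Fix $k$. By downward induction on $j=k,\dots,0$, we define maps $u_j\colon\Omega\to A_{\tau_1\dots\tau_j}$ depending only on $\omega_{j+1},\dots,\omega_k$. Let $u_k$ be any constant. Given $u_j$, with $j\geq1$, choose for each of its finitely many values $u$ some points $v_1,\dots,v_{m_j}\in A_{\tau_1\dots\tau_{j-1}}$ as in \eqref{e:split}, and put $u_{j-1}(\omega)=v_{\omega_j}$ when $u_j(\omega)=u$. Then, for all $\omega$,
\begin{equation}\label{e:bush}
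\|u_j(\omega)-\E_ju_{j-1}(\omega)\|\leq\delta_j,\qquad
\bigl(u_{j-1}(\omega^{j,i})-u_j(\omega)\bigr)(x_{j,i})\geq\epsilon .
\end{equation}
The point is that the vector $x_{j,i}$ depends neither on $\omega$ nor on $k$.

Put $\phi_k=u_0$. The first inequality in \eqref{e:bush} gives, by induction,
\[
\|u_j(\omega)-\E_j\phi_k(\omega)\|\leq\delta_1+\dots+\delta_j\leq\epsilon/8\qquad(0\leq j\leq k).
\]
For $1\leq j\leq k$ we have
\[
\int\bigl(\phi_k(\omega^{j,i})-\phi_k(\omega)\bigr)\,d\PP=\int\bigl((\E_{j-1}\phi_k)(\omega^{j,i})-(\E_j\phi_k)(\omega)\bigr)\,d\PP.
\]
Hence the second inequality in \eqref{e:bush} yields
\begin{equation}\label{e:finite}
\int\bigl(\phi_k(\omega^{j,i})-\phi_k(\omega)\bigr)(x_{j,i})\,d\PP\geq\frac{3\epsilon}4\qquad(j\leq k,\ i\leq m_j).
\end{equation}

Fix a free ultrafilter on $\N$. For $x\in X$, let $Sx\in L_\infty(\PP)$ be the weak$^*$ limit of the functions $\omega\mapsto\phi_k(\omega)(x)$ along this ultrafilter. Then $S$ is linear and $\|S\|\leq1$. Choose Borel representatives of $Sx$ for $x$ in a countable dense $\mathbb Q$-linear subspace of $X$. Outside one Borel null set, their values depend $\mathbb Q$-linearly on $x$ and are bounded by $\|x\|$. So there is a Borel map $\phi\colon\Omega\to(B_{X^*},w^*)$ such that, for each $x\in X$, we have $Sx=\phi(\cdot)(x)$ almost everywhere.

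The left-hand side of \eqref{e:finite} is the integral of $\phi_k(\cdot)(x_{j,i})$ against the function $m_j\mathbf 1_{\{\omega_j=i\}}-1$. Therefore \eqref{e:finite} passes to the limit, and $\phi$ satisfies \eqref{e:gain} with $\alpha=3\epsilon/4$. By Lemma~\ref{l:ell1}, $X$ contains $\ell_1$, a contradiction.
\end{proof}

We are now able to define the norm.

\begin{proposition}\label{p:norm}
If $X$ is separable and does not contain $\ell_1$, then $X^*$ has a dual norm which is rotund and has the Kadec property.
\end{proposition}

\begin{proof}
Let $u\in B_{X^*}=A_\emptyset$. By Proposition~\ref{p:wf}, there is no infinite sequence of patterns all of whose sets contain $u$. So $u$ satisfies the hypothesis of Lemma~\ref{l:stop} for some $\tau_1,\dots,\tau_k$. Carry out the construction for $\epsilon=1,\frac12,\frac13,\dots$, and let $(C_n)_{n\in\N}$ list all the nonempty sets obtained. They are convex weak$^*$ compact subsets of $B_{X^*}$, with the following property:
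\begin{itemize}
\item[($*$)] for every $u\in B_{X^*}$ and $\epsilon>0$, there are $n\in\N$ and a weak neighbourhood $V$ of $u$ such that $u\in C_n\cap V\subset u+\epsilon B_{X^*}$.
\end{itemize}
For $u\in X^*$, define
\[
F(u)=3\|u\|^2+\sum_{n=1}^\infty2^{-n}\bigl(u(d_n)^2+\dist(u,C_n)+\dist(-u,C_n)\bigr).
\]
The sets $C_n+rB_{X^*}$ are convex and weak$^*$ compact. Hence every term in this formula is nonnegative, convex and weak$^*$ lower semicontinuous. The function $F$ is even and norm continuous, and $F(0)\leq2$. It follows that $\{F\leq3\}$ is the unit ball of a dual norm $|\cdot|$, whose unit sphere is $\{F=3\}\subset B_{X^*}$. Since the vectors $d_n$ separate the points of $X^*$, the function $F$ is strictly convex, and $|\cdot|$ is rotund.

Let a net $(u_\xi)$ converge weakly to $u$, where $F(u_\xi)=F(u)=3$. Given $\epsilon>0$, take $n$ and $V$ as in ($*$), and put $G=2^{-n}\dist(\cdot,C_n)$. The function $F-G$ is weakly lower semicontinuous, so
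\[
\limsup_\xi G(u_\xi)=3-\liminf_\xi(F-G)(u_\xi)\leq G(u)=0.
\]
Let $v_\xi$ be a nearest point to $u_\xi$ in the weak$^*$ compact set $C_n$. Then $\|v_\xi-u_\xi\|\to0$, so $v_\xi\to u$ weakly. Eventually $v_\xi\in C_n\cap V$, and therefore $\limsup_\xi\|u_\xi-u\|\leq\epsilon$. Thus $|\cdot|$ has the Kadec property.
\end{proof}

The converse relies only on classical tools and does not require separability.

\begin{proposition}\label{p:converse}
If a Banach space $X$ contains $\ell_1$, then every dual norm on $X^*$ is weakly flat at some point.
\end{proposition}

\begin{proof}
The hypothesis is isomorphic, so it is enough to consider the dual of the given norm. Let $Z\subset X$ be isomorphic to $\ell_1$, and let $Q\colon Z\to C[0,1]$ be a bounded linear surjection. There is $c>0$ such that $\|Q^*\mu\|\geq c\|\mu\|$ for all $\mu\in M[0,1]$. Let $\delta_t$ denote the Dirac measure at $t$, and consider
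\[
H=\bigl\{(t,u)\in[0,1]\times\|Q\|B_{X^*}:u|_Z=Q^*\delta_t\bigr\}.
\]
This set is compact when $X^*$ carries the weak$^*$ topology. By the Hahn--Banach theorem, the first projection $\pi\colon H\to[0,1]$ is onto. Define $T\colon M(H)\to X^*$ by $(T\nu)(x)=\int_Hu(x)\,d\nu(t,u)$. This operator is bounded and weak$^*$ continuous, and $(T\nu)|_Z=Q^*(\pi_*\nu)$. Hence
\begin{equation}\label{e:lower}
\|T\nu\|\geq c\,\|\pi_*\nu\|\qquad(\nu\in M(H)).
\end{equation}

Let $\mathcal M$ be the set of probabilities $\nu\in M(H)$ such that $\pi_*\nu$ has no atoms. It is nonempty, since $\pi$ is onto. For each $k$, the probabilities on $[0,1]$ with an atom of mass at least $1/k$ form a weak$^*$ closed set. So $\mathcal M$ is a $G_\delta$ subset of a weak$^*$ compact set, and hence a Baire space. The function $\nu\mapsto\|T\nu\|$ is weak$^*$ lower semicontinuous, so its restriction to $\mathcal M$ is weak$^*$ continuous at some point $\nu$.

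Since $\pi_*\nu$ has no atoms, there are Borel functions $r_n\colon[0,1]\to\{-1,1\}$ which are orthonormal in $L_2(\pi_*\nu)$ and have mean zero. Put $\nu_n=(r_n\circ\pi)\nu$. The map $h\mapsto h\nu$ is bounded from $L_2(\nu)$ into $M(H)$, so $\nu_n\to0$ weakly. Moreover $\nu\pm\nu_n\in\mathcal M$. Consequently $T\nu_n\to0$ weakly and $\|T\nu\pm T\nu_n\|\to\|T\nu\|$. Finally, \eqref{e:lower} gives $\|T\nu\|\geq c$ and $\|T\nu_n\|\geq c$. Thus the norm is weakly flat at $T\nu$.
\end{proof}

\begin{theorem}\label{t:main}
Let $X$ be a separable Banach space.
\begin{enumerate}
\item If $X$ does not contain $\ell_1$, then $X^*$ has a dual ALUR norm. This norm is MLUR and has the Kadec property.
\item If $X$ contains $\ell_1$, then no dual norm on $X^*$ is MLUR or has the Kadec--Klee property.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), combine Proposition~\ref{p:norm}, Theorem~\ref{t:known}(i) and Lemma~\ref{l:flat}. For (ii), combine Proposition~\ref{p:converse} and Lemma~\ref{l:flat}.
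\end{proof}

We end the section with two consequences. A norm which is ALUR but not almost LUR is exhibited in \cite{DS}. For dual norms, the difference between the two notions survives every renorming.

\begin{corollary}\label{c:almost}
A separable Banach space $X$ has a nonseparable dual and does not contain $\ell_1$ if and only if $X^*$ has a dual ALUR norm but no dual almost LUR norm.
\end{corollary}

\begin{proof}
If a dual norm is almost LUR, then its predual norm is Fr\'echet smooth by \v Smulyan's lemma. By Theorem~\ref{t:known}(iii), $X^*$ therefore has a dual almost LUR norm exactly when it is separable. Now apply Theorem~\ref{t:main}.
\end{proof}

The equivalent norms on $X$ form a Baire space under uniform convergence on $B_X$. The method of Fabian, Zaj\'\i\v cek and Zizler \cite{FZZ} shows that the norms of Theorem~\ref{t:main}(i) are typical.

\begin{corollary}
Let $X$ be a separable Banach space not containing $\ell_1$. The equivalent norms on $X$ whose dual norm is ALUR form a residual set.
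\end{corollary}

\begin{proof}
Duality is a homeomorphism between the equivalent norms on $X$ and the dual norms on $X^*$, so we work with the latter. Fix a dual ALUR norm $r$. Let $G_k$ be the set of dual norms $p$ such that
\[
\sup_{B_{X^*}}\bigl|p^2-q^2-r^2/n\bigr|<1/n^2
\]
for some dual norm $q$ and some $n\geq k$. Each $G_k$ is open and dense. Let $p\in\bigcap_kG_k$, and let $R$ bound the original norm on the unit ball of $p$. The estimates below hold for arbitrarily large $n$, with the corresponding $q$.

Suppose that $p(u)=p(v)=p(\frac{u+v}2)=1$. The convexity of $q^2$ gives
\[
\tfrac12r(u)^2+\tfrac12r(v)^2-r\bigl(\tfrac{u+v}2\bigr)^2\leq2R^2/n.
\]
Since $r$ is rotund, it follows that $u=v$. Suppose next that $u_\xi\to u$ weakly and $p(u_\xi)=p(u)=1$. The weak lower semicontinuity of $q$ gives $\limsup_\xi r(u_\xi)^2\leq r(u)^2+2R^2/n$. Hence $r(u_\xi)\to r(u)$, and $u_\xi\to u$ in norm by the Kadec property of $r$. By Theorem~\ref{t:known}(i), $p$ is ALUR.
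\end{proof}

\section{A dual space of finite cotype}\label{s:example}
This section is devoted to Theorem~\ref{t:B}. The space is obtained by interpolation, in the manner of \cite{DFJP}, between a space of measures and the dual of a space of functions. The seminorm used for the functions is a real-valued version of Nisan's block sensitivity \cite{Nis}. With Section~\ref{s:nonsep} in mind, we work over an arbitrary infinite set $\Gamma$.

Let $\Delta=\{-1,1\}^\Gamma$, let $r_\gamma$ be the coordinate functions, and let $\C$ be the space of real functions on $\Delta$ that depend on finitely many coordinates. For $f\in\C$, put
\[
b(f)=\sup\sum_{i=1}^n|f(z^i)-f(z)|,
\]
where the supremum is taken over all $n\in\N$ and all $z,z^1,\dots,z^n\in\Delta$ such that the sets $\{\gamma:z^i(\gamma)\neq z(\gamma)\}$ are pairwise disjoint. If $f$ depends on $d$ coordinates, then $b(f)\leq2d\|f\|_\infty$. Thus $b$ is a seminorm on $\C$, and $b(r_\gamma)=2$. Suppose that a function $\Psi$ satisfies $|\Psi(a)-\Psi(a')|\leq\lambda\sum_n|a_n-a_n'|$ on the range of $(f_1,\dots,f_N)$, where $f_n\in\C$. Directly from the definition,
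\begin{equation}\label{e:chain}
b\bigl(\Psi(f_1,\dots,f_N)\bigr)\leq\lambda\sum_{n=1}^Nb(f_n).
\end{equation}

For a linear form $y$ on $\C$ and $k\in\N$, define
\[
p_k(y)=\sup\{y(f):f\in\C,\ \|f\|_\infty\leq1,\ b(f)\leq2^k\},\qquad
\|y\|^2=\sum_{k=1}^\infty\frac{p_k(y)^2}{k^2},
\]
and let $Y(\Gamma)$ be the space of those $y$ for which $\|y\|<\infty$. For a measure $\mu$ we have $p_k(\mu)\leq\|\mu\|_{M(\Delta)}$, so $M(\Delta)$ is continuously included in $Y(\Gamma)$.

\begin{lemma}\label{l:dual}
The space $Y(\Gamma)$ is the dual of a Banach space, which is separable if $\Gamma=\N$.
\end{lemma}

\begin{proof}
Let $E_k$ be the completion of $\C$ under the norm $k\max\{\|f\|_\infty,2^{-k}b(f)\}$. Its dual norm is $p_k/k$. The map $y\mapsto(y,y,\dots)$ identifies $Y(\Gamma)$ isometrically with the subspace of $(\bigoplus_kE_k^*)_{\ell_2}$ formed by the sequences whose terms all agree on $\C$. This subspace is weak$^*$ closed, so it is the dual of a quotient of $(\bigoplus_kE_k)_{\ell_2}$. If $\Gamma=\N$, then $\C$ has countable dimension and each $E_k$ is separable.
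\end{proof}

To estimate the cotype, we truncate a random sum of functions. This is a familiar device in duals of function spaces (compare \cite{Bou}). Here it is available because of \eqref{e:chain}.

\begin{proposition}\label{p:cotype}
The space $Y(\Gamma)$ has cotype $q$ for every $q>2$.
\end{proposition}

\begin{proof}
Let $y_1,\dots,y_N\in Y(\Gamma)$ and put $y_\theta=\sum_n\theta_ny_n$. Let $L=\sqrt{2\log(8N)}$, and let $m\geq0$ be the least integer with $2^m\geq\sqrt N$. We claim that, for every $k$,
\begin{equation}\label{e:shift}
\sigma:=\Bigl(\sum_{n=1}^Np_k(y_n)^2\Bigr)^{1/2}\leq2L\,\E\,p_{k+m}(y_\theta).
\end{equation}
We may assume $\sigma>0$. Put $c_n=p_k(y_n)/\sigma$, so that $\sum_nc_n^2=1$ and $\sum_nc_n\leq\sqrt N$. Choose $f_n\in\C$ with
\[
\|f_n\|_\infty\leq c_n,\qquad b(f_n)\leq2^kc_n,\qquad\sum_ny_n(f_n)\geq\tfrac34\sigma,
\]
and put $f_\theta=\sum_n\theta_nf_n$. For real $t$, let $\Lambda(t)=\max\{-L,\min\{t,L\}\}$ and $R(t)=t-\Lambda(t)$. Then
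\begin{equation}\label{e:twoterms}
\tfrac34\sigma\leq\E\,y_\theta(f_\theta)=\E\,y_\theta\bigl(\Lambda(f_\theta)\bigr)+\sum_ny_n(h_n),\qquad h_n=\E\,\theta_nR(f_\theta).
\end{equation}
We have $\|\Lambda(f_\theta)\|_\infty\leq L$ and, by \eqref{e:chain}, $b(\Lambda(f_\theta))\leq2^k\sqrt N\leq2^{k+m}$. Since $L\geq1$, the first term on the right in \eqref{e:twoterms} is at most $L\,\E\,p_{k+m}(y_\theta)$.

To estimate the second term, write $h_n=\Psi_n(f_1,\dots,f_N)$, where
\[
\Psi_n(a)=\E\,\theta_nR\Bigl(\sum_l\theta_la_l\Bigr)\qquad(a\in B_{\ell_2^N}).
\]
Notice that $(f_1,\dots,f_N)$ takes its values in $B_{\ell_2^N}$. By Hoeffding's inequality, for every $a$ in this ball the event $|\sum_l\theta_la_l|\geq L$ has probability at most $2e^{-L^2/2}=1/(4N)$. The function $R$ is $1$-Lipschitz and vanishes on $[-L,L]$. Integrating along the segment from $a$ to $a'$, we obtain
\[
|\Psi_n(a)-\Psi_n(a')|\leq\frac1{4N}\sum_l|a_l-a_l'|\qquad(a,a'\in B_{\ell_2^N}).
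\]
Since $\Psi_n(0)=0$, this inequality and \eqref{e:chain} give $\|h_n\|_\infty\leq1/(4\sqrt N)$ and $b(h_n)\leq2^k/(4\sqrt N)$. Hence
\[
\sum_ny_n(h_n)\leq\frac1{4\sqrt N}\sum_np_k(y_n)\leq\frac\sigma4,
\]
and \eqref{e:shift} follows from \eqref{e:twoterms}.

Now square \eqref{e:shift}, divide by $k^2$ and sum over $k$. Since $(k+m)/k\leq m+1$, we get
\[
\sum_{n=1}^N\|y_n\|^2\leq4L^2(m+1)^2\,\E\|y_\theta\|^2\leq C\log^3(2N)\,\E\|y_\theta\|^2
\]
for an absolute constant $C$. Order the vectors so that their norms decrease, and apply this estimate to $y_1,\dots,y_n$. By Jensen's inequality $\E\|\sum_{l\leq n}\theta_ly_l\|^2\leq\E\|y_\theta\|^2$, so
\[
\|y_n\|^2\leq C\,n^{-1}\log^3(2n)\,\E\|y_\theta\|^2\qquad(n\leq N).
\]
The series $\sum_n(n^{-1}\log^3(2n))^{q/2}$ converges for $q>2$, and the conclusion follows.
\end{proof}

For $s\in\{-1,0,1\}^\Gamma$, let $\mu_s$ be the product probability on $\Delta$ under which $r_\gamma$ has mean $s(\gamma)$ for every $\gamma$. Let $e_\gamma$ be the indicator function of $\{\gamma\}$. Observe that
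\begin{equation}\label{e:mid}
\mu_{s\pm e_\gamma}=\mu_s\pm r_\gamma\mu_s\quad\text{and}\quad\|r_\gamma\mu_s\|\geq1\qquad\text{whenever }s(\gamma)=0.
\end{equation}
The inequality holds because $p_1(r_\gamma\mu_s)\geq(r_\gamma\mu_s)(r_\gamma)=1$. The next lemma says that the measures $\mu_s$ retain one feature of the vertices of the ball of $\ell_\infty$.

\begin{lemma}\label{l:disjoint}
Let $\psi\in Y(\Gamma)^*$ and $\eta>0$. There is no infinite sequence $s,t_1,t_2,\dots$ of disjointly supported elements of $\{-1,0,1\}^\Gamma$ such that $|\psi(\mu_{s+t_i}-\mu_s)|>\eta$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that such a sequence exists. For suitable signs $\kappa_i$, the measures
\[
v_n=\frac1n\sum_{i=1}^n\kappa_i(\mu_{s+t_i}-\mu_s)
\]
satisfy $\psi(v_n)>\eta$ for all $n$. For $z\in\Delta$, let $z^i$ coincide with $t_i$ on $\supp t_i$ and with $z$ elsewhere. If $z$ has law $\mu_s$, then $z^i$ has law $\mu_{s+t_i}$. Hence, for $f\in\C$,
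\[
|v_n(f)|\leq\frac1n\int\sum_{i=1}^n|f(z^i)-f(z)|\,d\mu_s(z)\leq\frac{b(f)}n.
\]
So $p_k(v_n)\leq\min\{2,2^k/n\}$. By dominated convergence $\|v_n\|\to0$, a contradiction.
\end{proof}

The following proof adapts the argument used by Lindenstrauss and Troyanski for $\ell_\infty$ (see \cite[Section~II.7]{DGZ}). Together with Lemma~\ref{l:flat}, it completes the proof of Theorem~\ref{t:B}.

\begin{theorem}\label{t:example}
The space $Y(\N)$ is the dual of a separable Banach space and has cotype $q$ for every $q>2$. Every equivalent norm on $Y(\N)$ is weakly flat at some point.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{l:dual} and Proposition~\ref{p:cotype}. Let $|\cdot|$ be an equivalent norm on $Y(\N)$. We construct $s_k\in\{-1,0,1\}^\N$ and infinite sets $I_k\subset\N$ such that $s_k$ vanishes on $I_k$, starting from $s_0=0$ and $I_0=\N$.

Given $s_k$ and $I_k$, let $T_k$ be the set of all $s\in\{-1,0,1\}^\N$ that agree with $s_k$ outside $I_k$ and vanish on an infinite subset of $I_k$. Put $M_k=\sup_{s\in T_k}|\mu_s|$, which is finite. Choose $s_{k+1}\in T_k$ and a functional $\psi$ of $|\cdot|$-norm one such that $\psi(\mu_{s_{k+1}})>M_k-2^{-k}$. Let $J$ be the infinite set $\{n\in I_k:s_{k+1}(n)=0\}$, and let $n_k=\min J$. Split $J\setminus\{n_k\}$ into infinitely many infinite sets. By Lemma~\ref{l:disjoint}, one of them, which we call $I_{k+1}$, is such that $|\psi(\mu_s-\mu_{s_{k+1}})|\leq2^{-k}$ whenever $s$ agrees with $s_{k+1}$ outside $I_{k+1}$. Then $T_{k+1}\subset T_k$ and
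\begin{equation}\label{e:squeeze}
M_k-2^{1-k}\leq|\mu_s|\leq M_k\qquad(s\in T_{k+1}).
\end{equation}

The sets $I_k$ decrease and $n_k<\min I_{k+1}\leq n_{k+1}$. So $(s_k)$ converges pointwise to some $s$, which agrees with each $s_k$ outside $I_k$. In particular $s(n_l)=s_{l+1}(n_l)=0$ for all $l$. If $l>k$, then $n_l\in I_{k+1}$. It follows that $s$ and $s\pm e_{n_l}$ belong to $T_{k+1}$ whenever $l>k$. By \eqref{e:mid} and \eqref{e:squeeze},
\[
\lim_l|\mu_s\pm r_{n_l}\mu_s|=|\mu_s|.
\]
The functions $r_{n_l}$ are orthonormal in $L_2(\mu_s)$. Hence $r_{n_l}\mu_s\to0$ weakly in $M(\Delta)$, and so also in $Y(\N)$. By \eqref{e:mid}, this sequence is bounded away from $0$. Thus $|\cdot|$ is weakly flat at $\mu_s\neq0$.
\end{proof}

\section{The nonseparable setting}\label{s:nonsep}
By Proposition~\ref{p:converse}, each of the conditions (ii)--(iv) of Theorem~\ref{t:A} implies (i) in an arbitrary Banach space. The opposite direction does need separability. Avil\'es \cite{Avi} constructed nonseparable James tree spaces, which do not contain $\ell_1$, whose duals have no equivalent rotund norm and no equivalent Kadec norm.

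Duals of separable spaces always have rotund renormings, so Theorem~\ref{t:B} cannot be extended from MLUR to rotund norms. Over an uncountable set, however, our construction loses rotundity too, as $\ell_\infty(\Gamma)$ does by Day's theorem (see \cite[Section~II.7]{DGZ}).

\begin{theorem}
If $\Gamma$ is uncountable, then $Y(\Gamma)$ is a dual space of cotype $q$ for every $q>2$ which has no equivalent rotund norm.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:dual} and Proposition~\ref{p:cotype}, only the last assertion needs a proof. Let $|\cdot|$ be an equivalent norm, and let $T$ be the set of countably supported elements of $\{-1,0,1\}^\Gamma$. We construct $s_k\in T$ and countable sets $S_k\supset\supp s_k$, starting from $s_0=0$ and $S_0=\emptyset$.

Put $T_k=\{s\in T:s=s_k\text{ on }S_k\}$ and $M_k=\sup_{s\in T_k}|\mu_s|$. Choose $s_{k+1}\in T_k$ and $\psi$ of $|\cdot|$-norm one with $\psi(\mu_{s_{k+1}})>M_k-2^{-k}$. Take a maximal family of disjointly supported $t\in T$ that vanish on $\supp s_{k+1}$ and satisfy $|\psi(\mu_{s_{k+1}+t}-\mu_{s_{k+1}})|>2^{-k}$. It is finite by Lemma~\ref{l:disjoint}. Let $S_{k+1}$ be the union of $S_k$, $\supp s_{k+1}$ and the supports of the members of this family. Then $T_{k+1}\subset T_k$, and \eqref{e:squeeze} holds by maximality.

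Let $s$ be the pointwise limit of $(s_k)$ and pick $\gamma\notin\bigcup_kS_k$. Then $s$ and $s\pm e_\gamma$ belong to every $T_k$, so $|\mu_s|=|\mu_{s+e_\gamma}|=|\mu_{s-e_\gamma}|$. By \eqref{e:mid}, the norm $|\cdot|$ is not rotund.
\end{proof}

Finally, if $X$ is separable and $X^*$ has nontrivial type, then $X$ does not contain $\ell_1$, so Theorem~\ref{t:A} provides a dual ALUR norm. Theorem~\ref{t:B} shows that no cotype greater than $2$ can play the role of type here, even for norms which are not dual. The estimate in Proposition~\ref{p:cotype} loses a power of $\log N$, and it leaves the endpoint open.

\begin{problem}
Let $X$ be a separable Banach space whose dual has cotype $2$. Does $X^*$ admit an equivalent LUR norm?
\end{problem}

\end{document}
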